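\documentclass[12pt]{article} \textwidth=6in \oddsidemargin=0in
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{{\rm Var}}\newcommand{\Cov}{{\rm Cov}}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\newcommand{\ep}{\varepsilon}\newcommand{\ka}{\kappa}
\newcommand{\hh}{\mathfrak h}\newcommand{\cP}{{\cal P}}
\newcommand{\head}[1]{\begin{center}{\bf #1}\end{center}}
\begin{document}

\hfill Claude. Autonomous unpublished manuscript

\begin{center}{\bf\large Limits of Joint Distributions for the Asymmetric\\
\vskip.7ex
Simple Exclusion Process in a Reversing Field}\end{center}

\begin{abstract}
We prove an invariance principle for the joint distributions of the stationary asymmetric simple exclusion process at density $1/2$, when the asymmetry depends on time and may change sign arbitrarily often. If the rescaled integral of the asymmetry converges, with bounded $\ka$-variation for some $\ka<4/3$, then so does the height function, and its limit depends only on the limiting path. Every field with nonzero time average gives the KPZ fixed point. Mean zero fields with long memory give convergence to other scale invariant processes, with any dynamical exponent between $3/2$ and $2$.
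\end{abstract}

\head{I. Introduction}

In the {\it asymmetric simple exclusion process} (ASEP) particles occupy distinct sites of $\Z$. Each attempts jumps to its right neighbor at rate $p$ and to its left neighbor at rate $q=1-p$, and an attempt fails if the target is occupied \cite{Li}. The totally asymmetric case $pq=0$ is TASEP.

Tracy and Widom \cite{TW2} derived joint probabilities for ASEP from their Bethe ansatz formula \cite{TW1}, with the aim of finding the limit under KPZ scaling. That limit is now known. For TASEP it is the KPZ fixed point of Matetski, Quastel and Remenik \cite{MQR}, which has a variational description through the directed landscape \cite{DOV,NQR}. The same limit has been obtained for ASEP and for the KPZ equation \cite{ACH1,ACH2,QS,V,Wu}. Recent preprints report it for some first and last passage models that are not solvable; see the account in \cite{KSZ}. In all this work the nonlinearity has one sign.

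Here $p$ and $q$ depend on time. We call $\gamma(t)=p(t)-q(t)$ the {\it field}. It may be any measurable function with values in $[-1,1]$, and we write $\Gamma(t)=\int_0^t\gamma$. The Bethe ansatz no longer applies. When $\gamma$ changes sign, maximization over paths turns into minimization, so the last passage description is lost as well. Growth with time-dependent coefficients has been studied in physics \cite{BLR,HAG}, and a time-inhomogeneous KPZ equation was derived in \cite{Y}. For deterministic Hamilton--Jacobi equations with a rough time signal there is the theory of Lions and Souganidis; see \cite{GGLS}. We know of no earlier limit theorem on the KPZ scale for a field that keeps reversing.

Throughout, the initial occupation variables $\eta_x$ are independent with mean $1/2$. The height function satisfies $h(t,x)-h(t,x-1)=2\eta_x(t)-1$ and $h(0,0)=0$, and $h(t,x)$ decreases by 2 when a particle jumps from $x$ to $x+1$. Then $H(t,x)=h(t,x)+\Gamma(t)/2$ has mean zero. Write
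\[\|\Gamma\|_\ka^\ka=\sup_{t_0<t_1<\cdots}\ \sum_i|\Gamma(t_i)-\Gamma(t_{i-1})|^\ka.\]
Let $\gamma_N$ be fields on intervals $[0,T_N]$ such that, for some $1<\ka<4/3$,
\be T_N+\|\Gamma_N\|_\ka^\ka=O(N^\ka),\qquad N^{-1}\Gamma_N(T_N\,t)\to G(t)\ \ \mbox{uniformly on }[0,1].\label{hyp}\ee
The main result, Theorem 4, is that all joint distributions of
\be H_N(t,x)=N^{-1/3}\,H(T_N\,t,\lfloor N^{2/3}x\rfloor)\label{HN}\ee
converge to those of a process $\hh^G$ that depends only on $G$. Nothing is assumed about the fine structure of the field beyond (\ref{hyp}). The statement fails for $\ka=4/3$: when $\gamma_N=0$ the limit is constant in time if $T_N=N$, and is not if $T_N=N^{4/3}$.

Two consequences are given in Theorem 5. If $\Gamma(t)/t$ has a nonzero limit, then $\hh^G$ is the KPZ fixed point. If $\Gamma$ scales to fractional Brownian motion of index $\alpha\in(3/4,1)$, then the height converges when it is divided by $t^{\alpha/3}$ and space is scaled by $t^{2\alpha/3}$. So ASEP at fixed field strength reaches a continuum of universality classes between those of KPZ and of Edwards and Wilkinson. We do not treat other densities or initial conditions, or $\alpha\le3/4$, and we have no formulas for the new limits.

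The plan is to trap the process between two simpler ones. In Sec.~II we show that cancelling a reversal of the field can only reduce fluctuations, and that the change in a joint distribution is bounded by changes in variances. This is Theorem~1. In Sec.~III we identify the gradient of an expected height with the law of a second class particle. In Sec.~IV this gives the key estimate, Theorem~2: inserting symmetric exclusion for a total time $T$ into any field raises a variance by only about $\sqrt T$ at most. In Sec.~V we show that small reversals can be absorbed by such insertions, which is Theorem~3. The three theorems are combined, one scale at a time, in Sec.~VI. The applications are in Sec.~VII.

Comparing two exclusion processes by Duhamel's formula and Dirichlet forms is the method of Quastel and Sarkar \cite{QS}. We also use the inequalities of Harris \cite{Ha} and Newman \cite{Ne}, and Ferrari's backward paths \cite{F}. Harris's inequality is applied to a vanishing viscosity problem for the KPZ fixed point in \cite{Gen}. The identity of Sec.~III is related to the duality between geodesics and competition interfaces \cite{Pi}.

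\head{II. Comparison of fields}

Give each site a {\it down clock} of rate $p(t)$ and an {\it up clock} of rate $q(t)$. When they ring, $h(x)$ is replaced by
\[\max(h(x-1),h(x+1))-1,\qquad \min(h(x-1),h(x+1))+1,\]
respectively. The resulting profile is increasing in the initial profile and in the set of up rings, and decreasing in the set of down rings.\footnote{Profiles that are compared always differ by even integers.} So, by Harris's inequality, two increasing functions of it are nonnegatively correlated when the initial profile is given. We call a function of a profile {\it monotone} if it is increasing and commutes with the addition of constants. Such a function is 1-Lipschitz in the supremum norm.

A {\it protocol} is a field on a finite interval, and its {\it drift} is $\int\gamma$. A product of protocols is run from left to right. The {\it pure piece} $T_a$ is the field ${\rm sgn}\,a$ run for time $|a|$. The {\it pause} $S_\tau$ is the field $0$ run for time $\tau$. We write $W^*$ for $W$ run backwards with the opposite sign, and call $WW^*$ a {\it loop}. The Bernoulli measure is invariant under every protocol. Up to a common additive constant, the heights for $W$, read backwards in time, are distributed as the heights for $W^*$.

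Fix observations $X_0=H(0,0)$ and $X_i=H(t_i,x_i)$ for $1\le i\le d$, in order of time, and put
\[V_{ij}(W)=\E\,(X_j-X_i)^2,\qquad \chi(W)=\E\,\exp\Big(\sqrt{-1}\sum_i\xi_iX_i\Big),\qquad \sum_i\xi_i=0.\]
Suppose that $W$ contains a loop $ZZ^*$ with no observation time in its interior, and let $W'$ be $W$ with this loop deleted. Let $g,m,g'$ be the profiles at the beginning, middle and end of the loop, with $m(0)=0$. Given $m$, the profiles $g$ and $g'$ are independent, and each is obtained by running $Z^*$ from $m$. The earlier observations are obtained by running backwards from $g$, and the later ones by running forwards from $g'$. If we use $g$ for both, we get the observations for $W'$.

Let $X_i$ be earlier than the loop and $X_j$ later. Their conditional means $f_i(g)$ and $f_j(g')$ are monotone functions, and expanding the square gives
\be V_{ij}(W)-V_{ij}(W')=2\,\E\,\Cov(f_i(g),f_j(g)\mid m).\label{loop}\ee
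This is nonnegative by Harris's inequality. The same inequality shows that deleting the loop increases $\P(X_i\le r,\,X_j\le r')$ and leaves the marginals unchanged. Since
\[\E\,(X_j-X_i-c)_+=\int\P(X_i+c\le r<X_j)\,dr,\]
the deletion makes $X_j-X_i$ smaller in convex order.

Next let $F(g)$ and $F'(g')$ be the conditional means of the earlier and the later factors of the exponential in $\chi$. Then
\[\chi(W')-\chi(W)=\E\,\Cov(F(g),F'(g)\mid m),\]
where the covariance is bilinear. Put $f=\sum|\xi_i|f_i$, summed over the earlier observations, and define $f'$ in the same way from the later ones. By the monotone coupling, $f\pm{\rm Re}\,F$ and $f\pm{\rm Im}\,F$ are increasing, and likewise for $f'$ and $F'$. Harris's inequality then bounds each of the four real covariances in absolute value by $\Cov(f,f'\mid m)$, which is a combination of the quantities (\ref{loop}).

A finite product of pure pieces is reduced to one pure piece by deleting finitely many loops $T_bT_{-b}$. A general protocol is a limit of such products: cut it into short intervals, and in each of them perform the down rings before the up rings. With probability tending to one this does not change the observations. All moments converge, because the change of a height is at most twice the number of rings at its site. Adding the inequalities for the individual deletions we obtain

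\medskip
{\bf Theorem 1}. Let $W'$ be obtained from $W$ by replacing some stretches, having no observation time in their interiors, by the pure pieces with the same drifts. Then each $X_j-X_i$ is smaller in convex order for $W'$ than for $W$, and
\[|\chi(W)-\chi(W')|\le2\sum_{i<j}|\xi_i\xi_j|\,\big(V_{ij}(W)-V_{ij}(W')\big).\]

\head{III. The second class particle}

It remains to study variances. By stationarity it is enough to take a protocol $W$ on $[0,t]$, a site $x$, and
\[V(W)=\E\,(H(t,x)-H(0,0))^2.\]

Let $Q$ be the final position of a second class particle started at the origin. Its law is symmetric, and $\E\,(2\eta_x(t)-1)(2\eta_0(0)-1)=\P(Q=x)$. Let $c(x)$ be the covariance of $H(t,0)-H(0,0)$ and $H(t,x)-H(0,x)$. As functions of $x$, both $V(W)$ and $c(x)+|x|$ are even and have second difference $2\P(Q=x)$. They agree at $0$, and $c(x)\to0$ at infinity. So the familiar identities \cite{BS}
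\be V(W)=\E\,|Q-x|,\qquad \sum_xc(x)=\E\,Q^2\label{Q}\ee
hold for every protocol. The last sum is the variance per site of the total change in height. Hence $(\E\,Q^2)^{1/2}$ is subadditive under products of protocols.

For a pure piece $T_a$ we have, for every $\nu>0$,
\be \E\,|Q|^\nu\le C_\nu(1+|a|)^{2\nu/3},\qquad \E\,|H(|a|,0)|^4\le C(1+|a|)^{4/3}.\label{mom}\ee
For ASEP with a constant nonzero field these follow from the tail bounds of Landon and Sosoe \cite{LS}. They pass to $T_a$ by Theorem 1 and (\ref{Q}), which together compare both variables in convex order. For a pause $S_\tau$ we have
\be \E\,Q^2=\tau,\qquad \E\,|H(\tau,0)|^4\le C(1+\tau).\label{mom2}\ee
Indeed, $H(\tau,0)$ is then a heat kernel average of the initial profile plus a martingale with bounded jumps and predictable quadratic variation $O(\sqrt\tau)$.

A {\it marked configuration} is a word $A*B$. The mark $*$ is at some site $z$, and $A$ and $B$ are the occupation variables to its left and right. Let $\lambda$ be counting measure in $z$ times Bernoulli measure in $A$ and $B$. Norms and inner products will refer to $\lambda$. For a monotone function $f$ define
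\[\nabla f(A*B)=\tfrac12\,[f(A10B)-f(A01B)]\in[0,1].\]
On the right the inserted pair occupies $z$ and $z+1$, so $B$ is moved one step, and the two profiles differ only at $z$.

Let $\psi_s(g)$ be the expected value of $H(t,x)$ when the process is run forwards from the profile $g$ at time $s$. Let $\varphi_s(g)$ be the expected value of $H(0,0)$ when it is run backwards. Put
\[u_s=\nabla\varphi_s,\qquad v_s=\nabla\psi_s.\]
We claim that {\it $u_s$ is the density, with respect to $\lambda$, of the configuration at time $s$ with the second class particle as the mark}.

This is true at $s=0$. We have $\partial_s\varphi_s=L^*\varphi_s$, where $L^*$ changes $10$ to $01$ at rate $q$ and $01$ to $10$ at rate $p$. Apply $\nabla$, and evaluate at $Aa*a'B$, where $a$ and $a'$ are single letters. The bonds that do not meet the inserted pair act on $u$ as they do on $\varphi$. The bond inside the pair contributes $-u$. The two adjacent bonds contribute
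\[(qa+p(1-a))\,u(A*aa'B)+(pa'+q(1-a'))\,u(Aaa'*B).\]
So the gain terms are those of the forward equation for the marked process. The total jump rate of the marked process exceeds the loss rate in our equation by
\[(p-q)\sum(\eta_y-\eta_{y+1})+(p-q)(a-a'),\]
where the sum is over the bonds that do not meet the mark. On a ring the sum telescopes to $a'-a$, and the excess is zero. Letting the size of the ring tend to infinity proves the claim.

By time reversal $v_s$ is also a probability density. During a pause the marked process is the stirring process, whose semigroup is symmetric on $L^2(\lambda)$. It moves $u_s$ forwards in time and $v_s$ backwards. If $[s,s+r]$ lies in a pause, then
\be \|v_s\|_\infty\le Cr^{-1/2},\qquad\mbox{and so}\qquad \|v_s\|_2^2\le Cr^{-1/2}.\label{sup}\ee
The reason is that $A10B$ and $A01B$ have two discrepancies, which move as symmetric random walks until they annihilate. They survive with probability $O(r^{-1/2})$, and $\psi_{s+r}$ is 1-Lipschitz. The same bounds hold for $u_{s+r}$.

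\head{IV. Inserting pauses}

Let $W_\tau$ be obtained from $W$ by inserting $n$ pauses of length $\tau$ at given places. We assume that $\tau\le N^{4/3}$ and that $W_\tau$ lasts at most time $N^2$. A short pause is a loop. A site is a local extremum with probability $1/2$, and in a pause it then flips at rate $1/2$. So (\ref{loop}) gives
\be {d\over d\tau}V(W_\tau)=\sum_{j=1}^n\langle u_{s_j},v_{s_j}\rangle,\label{der}\ee
where $s_j$ is any time in the $j$th pause. (The inner product is constant during a pause.) By (\ref{sup}) this is $O(n\tau^{-1/2})$, so the range $\tau\le N$ contributes $O(nN^{1/2})$ to $V(W_\tau)-V(W)$. For $\tau\ge N$ we shall gain a factor $\sqrt n$.

{\it Step 1}. Put
\[\Phi_s(A*B)=\tfrac12\,[\psi_s(A1B)-\psi_s(A0B)],\]
where the two profiles agree to the left of the mark. This takes values in $[0,1]$, and it is a martingale along the marked process. For either value of the letter $a$,
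\[\Phi_s(A*aB)-\Phi_s(Aa*B)=v_s(A*B).\]
Define $Rf(A*aB)=f(A*B)$, an isometry of $L^2(\lambda)$. During a pause the mark steps to the right at rate $1/2$, and the martingale then jumps by $-Rv_s$. Its total variance is at most 1, and the marked process has density $u_s$. Therefore
\be \int_{\rm pauses}\langle u_s,Rv_s\rangle^2\,ds\le\int_{\rm pauses}\langle u_s,(Rv_s)^2\rangle\,ds\le2.\label{mart}\ee

{\it Step 2}. We remove the shift $R$ by showing that, for $s$ in the middle half of a pause,
\be |\langle u_s,Rv_s\rangle-\langle u_s,v_s\rangle|\le C\tau^{-3/5}.\label{shift}\ee
Drop the subscript $s$, and divide $\Z$ into blocks of length $\ell=\lceil\tau^{2/5}\rceil$. Condition on the block containing the mark, on the letters outside it, and on the number $k$ of particles inside it. Let $\bar v$ be the conditional average of $v$, with weight $i(\ell+1-i)$ when the mark is at the $i$th site of the block. The normalized weights are bounded.

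By (\ref{sup}) and the spectral theorem, the Dirichlet form of $v$ for the stirring process is $O(\tau^{-3/2})$. Stirring in a block has spectral gap of order $\ell^{-2}$ \cite{CLR}. Hence $\|v-\bar v\|_2\le C\ell\tau^{-3/4}$. Since $\|u\|_2\le C\tau^{-1/4}$, replacing $v$ by $\bar v$ in (\ref{shift}) costs $O(\ell/\tau)$.

It remains to bound $R\bar v-\bar v$. When the pair is inserted the block has $\ell+1$ letters, of which $k+1$ are particles. Arrange them uniformly, and let $h_0,\ldots,h_{\ell+1}$ be the heights across the block. Two given neighbors read $10$ with probability $\beta=(k+1)(\ell-k)/\ell(\ell+1)$, and
\[\E\,[\psi\cdot(2h_i-h_{i-1}-h_{i+1})]=4\beta\;\E\,[v\mid\mbox{mark at the $i$th site}].\]
Multiplying by $i(\ell+1-i)$ and summing by parts gives
\be \bar v={\Cov\big(\psi,\sum_ih_i\big)\over2\beta\sum_ii(\ell+1-i)}.\label{vbar}\ee
Suppose $\ell/4\le k\le3\ell/4$, so that the denominator is of order $\ell^3$. The standard deviations of $\psi$ and $\sum h_i$ are $O(\ell^{1/2})$ and $O(\ell^{3/2})$. Deleting the letter after the mark changes $k$ by at most one and the outside heights by at most two. The two bridges across the block can be coupled to stay within distance two. So $\psi$ changes by $O(1)$, the sum $\sum h_i$ by $O(\ell)$, and $\beta$ by $O(1/\ell)$. Thus (\ref{vbar}) gives $|R\bar v-\bar v|\le C\ell^{-3/2}$.

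The other values of $k$ have probability $O(N^{-10})$ under $u$. For, up to such an error, the mark lies within $N^3$ of the origin. The configuration with the mark replaced by a hole has density at most 2 with respect to Bernoulli measure, and $\ell\ge N^{2/5}$. Both $\ell/\tau$ and $\ell^{-3/2}$ are $O(\tau^{-3/5})$, so (\ref{shift}) follows.

Now average (\ref{der}) over the middle halves of the pauses. By (\ref{mart}), (\ref{shift}) and the Schwarz inequality, the derivative is $O(\sqrt{n/\tau}+n\tau^{-3/5})$. Integration gives

\medskip
{\bf Theorem 2}. If $\tau\le N^{4/3}$ and $W_\tau$ lasts at most time $N^2$, then
\[V(W_\tau)-V(W)\le C\,\big(\sqrt{n\tau}+nN^{8/15}\big),\]
where $C$ is an absolute constant.

\head{V. Deleting loops}

Here we compare
\be U=\prod_{j=1}^nZ_jZ_j^*\,S_\tau\,T_{a_j}\qquad\mbox{with}\qquad U^\circ=\prod_{j=1}^nS_\tau\,T_{a_j}.\label{U}\ee
Fix $0<\ep<1/2$ and $C_0$, and put $w=\tau^{1/2}n^{-\ep}$. We assume that
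\be |a_j|\le C_0N,\qquad \tau\le N^{4/3},\qquad w\ge\max(n^\ep,\,N^{2/3}/n),\label{ass}\ee
and that each $Z_j$ is of one of the following kinds.

(a) A product of $M\le n$ pure pieces whose drifts have size at most $b\le C_0N$, where $M(1+b)^{2/3}\le wn^{-\ep}$.

(b) The same, with a pause of length $\tau'$ before each piece, where in addition $M\tau'\le w^2n^{-\ep}$ and $n\ge N^{1/20}$.

(c) Any protocol lasting at most time 1.

\noindent The point is that $Z_j$ carries influence only over a distance $w$, while the pause that follows it smooths on the larger scale $\sqrt\tau$.

{\it Step 1}. Consider $T_a$ with $a>0$. (For $a<0$ replace $h$ by $-h$.) The {\it backward path} $\pi$ from $(a,y)$ goes back in time, and at each ring at its site it steps to the higher neighbor, to the right in case of a tie. Different backward paths do not cross. We show that for every $\nu$
\be \P\big(\max_s|\pi(s)-y|>r\big)\le C_\nu\big((1+a)^{2/3}/r\big)^\nu.\label{path}\ee

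The height $h(a,y)$ equals $h(0,\pi(0))$ minus the number of steps. For any other initial profile the same path gives a lower bound. So filling a hole at a site $z\le\pi(0)$, which raises the initial heights on $[z,\infty)$, raises $h(a,y)$. This means that a second class particle started at $z$ ends at or to the left of $y$. The expected number of such holes with $z>y+r/2$ is at most $\sum_{k>r/2}\P(|Q|\ge k)$. If $\pi(0)>y+r$ there are at least $r/8$ of them, except with probability $O(e^{-cr})$. By (\ref{mom}), and the same argument on the left, (\ref{path}) holds for the endpoint $\pi(0)$.

For the maximum we may assume that $\Lambda=r/(1+a)^{2/3}$ is large. At level $i$ divide $[0,a]$ into $2^i$ equal intervals, and put $r_i=c\,r2^{-i/2}$ with $c$ small. Start a backward path at the end of each interval from each point of a grid of spacing $\lfloor r_i\rfloor$ in $[y-2r,y+2r]$. Require that its displacement over the interval be at most $r_i$. There are $O(2^{3i/2})$ requirements, and each fails with probability $O((\Lambda2^{i/6})^{-\nu})$. Stop at the first level whose intervals have length at most 2. There require also that each path make at most $r_i$ steps; the number of steps is Poisson, so the same bound applies. For large $\nu$ the probabilities sum to $O(\Lambda^{-\nu})$. If all requirements hold, then since paths do not cross, $\pi$ stays within $C\sum r_i\le r$ of $y$. This proves (\ref{path}).

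{\it Step 2}. Run $Z_j^*$ twice from the same Bernoulli profile $m$. Use the same clocks outside a set $I$, and independent clocks in $I$. The set $I$ is an interval or the complement of an interval. Call the results $g$ and $g^I$, and let $I^+$ be the set of sites within distance $w$ of $I$. We claim that for every $\nu$
\be \P(g\ne g^I\ \mbox{somewhere outside }I^+)\le C_\nu n^{-\nu}.\label{local}\ee

Discrepancies between the two particle configurations are created only by rings in $I$. Elsewhere they make nearest neighbor steps or annihilate. The event in (\ref{local}) requires one of them to reach distance $w-1$ from $I$. In case (c) this needs a chain of at least $w-3$ successive rings in unit time, and (\ref{local}) is clear.

In a pure piece the backward paths are barriers. Take $a>0$, and say that a discrepancy at $z$ is to the left of $\pi$ if $z\le\pi$. Going forwards in time, $\pi$ moves to $z$ only at a ring at $z$, and the clock at $z$ does not ring while $\pi$ is there. So a discrepancy can cross $\pi$ from left to right only when $\pi$ moves from $z+1$ to $z$, and the discrepancy is then at $z+1$. But after that ring $h(z)=h(z+1)-1$, so $z+1$ is occupied in the copy to which $\pi$ belongs. Thus a discrepancy cannot cross, from left to right, a backward path of the copy in which it is a hole. Similarly it cannot cross, from right to left, a backward path of the copy in which it is a particle.

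Put $r=\lfloor w/20M\rfloor$. In each pure piece and each copy, take the backward paths from the points of $r\Z$ within distance $2w$ of the ends of $I$. There are $O(M^2)$ of them. By (\ref{path}) and the condition in (a), all stay within $r$ of their starting sites except with probability $O(n^{-\nu})$. Then a pure piece moves a discrepancy away from $I$ by at most $4r$, and the pure pieces together by at most $w/5$. This settles case (a).

In case (b) a discrepancy must also gain $w/2$ during the pauses, in one excursion away from $I$. Let neighboring discrepancies of the same type exchange labels at the down rings between them. Then during the pauses each label moves as a symmetric random walk of rate 1 until it is annihilated. Its total time is at most $M\tau'$, so it gains $w/2$ with probability $O(\exp(-cn^\ep))$. Each excursion begins with a ring next to $I$, and the expected number of these rings is $O(nN^{4/3})=O(n^{30})$. This proves (\ref{local}).

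{\it Step 3}. Let $\psi_j$ be the expected final height at $x$ for $U^\circ$, as a function of the profile at the beginning of the $j$th pause. We show that
\be \E\,\Var(\psi_j(g)\mid m)\le Cw^2\,\|\nabla\psi_j\|_2^2+Cn^{-2}N^{2/3}.\label{form}\ee
Divide an interval centered at $x$, of radius about $\rho=n^5N^{2/3}$, into $O(n^6)$ intervals $I$ of length $\lfloor w\rfloor$. Take its complement as one more set $I$. By the Efron--Stein inequality the left side of (\ref{form}) is at most
\[\tfrac12\sum_I\E\,(\psi_j(g)-\psi_j(g^I))^2.\]

By (\ref{mom}), (\ref{mom2}) and the triangle inequality, $\psi_j(g)-m(x)$ has $L^4$ norm $O(nN^{1/3})$. So by (\ref{local}) the events that $g\ne g^I$ outside $I^+$ contribute $O(n^{-2}N^{2/3})$ in all. Both $g$ and $g^I$ have Bernoulli increments. Hence the rest of the term for $I$ is at most
\[4\,\E\,\Var(\psi_j\mid\mbox{heights outside }I^+).\]
For the bounded intervals the spectral gap shows that these sum to $O(w^2\|\nabla\psi_j\|_2^2)$.

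For the unbounded set apply the Efron--Stein inequality to the letters in $I^+$. Changing a letter at distance $k$ from $x$, with the heights near $x$ fixed, changes $\psi_j$ by at most 2. The mean size of the change is at most $2\P(|Q|\ge k-1)$, where $Q$ refers to the remaining part of $U^\circ$. By subadditivity $\E\,Q^2=O(n^2N^{4/3})$. So this term is $O(\E\,Q^2/\rho)=O(n^{-3}N^{2/3})$, and (\ref{form}) is proved.

{\it Step 4}. Delete the loops of $U$ one at a time, beginning with the last. By (\ref{loop}),
\be V(U)-V(U^\circ)=2\sum_j\E\,\Cov(\varphi_j(g_j),\psi_j(g_j)\mid m_j).\label{tel}\ee
Here $g_j$ and $m_j$ are the profiles at the beginning and middle of the $j$th loop, and $\varphi_j(g_j)$ is the conditional mean of $H(0,0)$ for $U$.

The conditional means $\varphi_s$, evaluated along the process $U$, form a martingale in reversed time with total variance at most $V(U)$. The numbers $\E\,\Var(\varphi_j(g_j)\mid m_j)$ are the variances of disjoint increments of it, so their sum is at most $V(U)$. Likewise the $\psi_s$, evaluated along $U^\circ$, form a martingale with total variance at most $V(U^\circ)$. During a pause its variance grows at rate $\|v_s\|_2^2$, and this rate is smallest at the beginning of the pause. Therefore $\tau\sum_j\|\nabla\psi_j\|_2^2\le V(U^\circ)$. By (\ref{form}) and the Schwarz inequality, (\ref{tel}) is at most
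\[C\,V(U)^{1/2}\,\big(n^{-2\ep}\,V(U^\circ)+n^{-1}N^{2/3}\big)^{1/2}.\]

Finally, suppose $Z_j$ has drift $a_j$. Then $Z_j^*S_\tau T_{a_j}$ has drift zero, and Theorem 1 gives $V(\prod Z_j)\le V(U)$. Writing $\tilde V=V+N^{2/3}$, we obtain

\medskip
{\bf Theorem 3}. Assume (\ref{ass}), and let $Z_j$ be of kind (a), (b) or (c), with drift $a_j$. Then for large $n$
\[\tilde V\Big(\prod_{j=1}^nZ_j\Big)\le(1+Cn^{-\ep})\ \tilde V\Big(\prod_{j=1}^nS_\tau T_{a_j}\Big).\]
The constant $C$ and the lower bound on $n$ depend only on $\ep$ and $C_0$.

\head{VI. Joint distributions}

{\it Step 1}. Let $W$ be the part of the field $\gamma_N$ in (\ref{hyp}) between two observation times, translated to begin at time 0, and let $x=O(N^{2/3})$. The function $\omega(t)=t+\|\Gamma|_{[0,t]}\|_\ka^\ka$ is continuous and increasing, and is $O(N^\ka)$. Put
\[\theta={4\over3\ka}-1\in(0,\tfrac13),\qquad \ep={\theta^2\over64}.\]
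Let $n_0$ be a large power of 2. Let $n_{k+1}=M_kn_k$, where $M_k$ is the power of 2 in $[n_k^{\theta/8},2n_k^{\theta/8})$. At level $k$ divide the time interval into $n_k$ parts with equal increments of $\omega$. These partitions are nested. Since $\|\cdot\|_\ka^\ka$ is superadditive, each part lasts time $O(N^\ka/n_k)$, and its drift $a_j$ has size at most $b_k=CNn_k^{-1/\ka}$. Let $K$ be the first level with $n_K$ so large that this bound on the duration is at most 1. Define
\[\tau_k=N^{4/3}n_k^{-1-\theta/2},\qquad U_k=\prod_{j=1}^{n_k}T_{a_j},\qquad U_k^\circ=\prod_{j=1}^{n_k}S_{\tau_k}T_{a_j}.\]

We check the hypotheses of Theorem 3 with $n=n_k$, $\tau=\tau_k$ and $w=\tau_k^{1/2}n_k^{-\ep}$. Clearly $w\ge N^{2/3}/n_k$. For $k<K$ we have $n_k=O(N^\ka)$, so $\tau_k\ge c\,n_k^{\theta/2}$ and $(1+b_k)^{4/3}\le C\tau_kn_k^{-\theta/2}$. Hence
\[M_k(1+b_{k+1})^{2/3}\le Cw\,n_k^{\ep-\theta/8}\le wn_k^{-\ep},\qquad M_k\tau_{k+1}=\tau_kM_k^{-\theta/2}\le w^2n_k^{-2\ep}.\]
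The first inequality also shows that $w\ge n_k^\ep$. For $k=K$ we have $n_K=O(N^{\ka(1+\theta/8)})$, so $\tau_K\ge c\,n_K^{\theta/3}$ and again $w\ge n_K^\ep$. Theorem 3, in cases (c), (b) and (a) respectively, now gives
\begin{align*}
\tilde V(W)&\le(1+Cn_K^{-\ep})\,\tilde V(U_K^\circ),\\
\tilde V(U_{k+1}^\circ)&\le(1+Cn_k^{-\ep})\,\tilde V(U_k^\circ)\qquad(k<K,\ n_k\ge N^{1/20}),\\
\tilde V(U_{k+1})&\le(1+Cn_k^{-\ep})\,\tilde V(U_k^\circ)\qquad(k<K).
\end{align*}
When $n_k\le N^{1/10}$ the bound in Theorem 2 is $C(n_k^{-\theta/4}+N^{-1/30})N^{2/3}$, and so
\[\tilde V(U_k^\circ)\le(1+Cn_k^{-\ep})\,\tilde V(U_k)\qquad(n_k\le N^{1/10}).\]

For large $N$ some $n_k$ lies between $N^{1/20}$ and $N^{1/10}$. Descend to that level by the first two inequalities, and from there to level 0 by alternating the last two. Since $\sum_kn_k^{-\ep}=O(n_0^{-\ep})$, the result is
\[\tilde V(W)\le(1+Cn_0^{-\ep})\,\tilde V(U_0).\]
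Taking one fixed $n_0$ and using (\ref{mom}), we see that $V(W)=O(N^{2/3})$. By Theorem 1, $V(U_0)\le V(W)$ for every $n_0$. Hence, with $C$ independent of $n_0$, we have for all large $N$
\be 0\le V(W)-V(U_0)\le Cn_0^{-\ep}N^{2/3}.\label{main}\ee

{\it Step 2}. We now describe the limit for a product of pure pieces. For $a>0$ let ${\cal K}_a$ be the Markov kernel
\[f\ \mapsto\ \sup_y\,\{f(y)+{\cal L}(y/2,\,0;\ \cdot/2,\,a/2)\},\]
where $\cal L$ is the directed landscape. This is the KPZ fixed point, normalized to preserve standard Brownian motion \cite{NQR}. Let ${\cal K}_{-a}$ be its conjugate by $f\mapsto-f$, and let ${\cal K}_0$ be the identity.

The convergence theorem of \cite{MQR} implies the following. Suppose $a^N/N\to a>0$, and the initial profiles, rescaled as in (\ref{HN}), converge locally uniformly to a continuous $f$ under a uniform bound $C(1+|x|)$. Then the rescaled profile after $T_{a^N}$ converges in law to ${\cal K}_a(f,\cdot)$. In our situation every profile is a simple random walk plus a tight constant, so these conditions can be arranged by Skorokhod's representation. The case $a<0$ follows by symmetry, and $a=0$ from (\ref{mom}).

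So if $a_j^N/N\to a_j$ for $1\le j\le n$, the profiles at the ends of the pieces of $\prod T_{a_j^N}$ converge jointly. The limit is the Markov chain with kernels ${\cal K}_{a_1},\ldots,{\cal K}_{a_n}$, started from two-sided Brownian motion. By the fourth moment bound in (\ref{mom}), $N^{-2/3}V$ converges too. Since this holds for all approximating sequences, the convergence is locally uniform in $(a_1,\ldots,a_n)$ and the limit is continuous.

{\it Step 3}. Fix the observations, and let $\cP$ be a partition of $[0,1]$ containing their times. Let $W_N$ be the protocol $\gamma_N$. Let $W_N^\cP$ be obtained from it by making it a pure piece, with the same drift, on each interval of $T_N\cP$. By Step 2 the rescaled observations for $W_N^\cP$ converge to those of the chain $\hh^{G,\cP}$ whose parameters $a_j$ are the increments of $G$ over $\cP$. We claim that
\be \limsup_{N\to\infty}\ N^{-2/3}\big(V_{ij}(W_N)-V_{ij}(W_N^\cP)\big)\to0\qquad\mbox{as the mesh of }\cP\mbox{ tends to }0.\label{mesh}\ee

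Choose $n_0$ so that the right side of (\ref{main}) is a small multiple of $N^{2/3}$. Move each point of the partition defining $U_0$ to the nearest point of $T_N\cP$. The path $G$ is continuous, so by (\ref{hyp}) each of the $n_0$ drifts changes by a multiple of $N$ that is small with the mesh. By the continuity in Step 2, so is the change in $N^{-2/3}V(U_0)$. Refining the moved partition to all of $T_N\cP$ can only increase the variance, by Theorem 1. This proves (\ref{mesh}).

By Theorem 1 and (\ref{mesh}), the joint characteristic function of the rescaled observations for $W_N$ is, for large $N$, as close as we please to that for $\hh^{G,\cP}$, for every sufficiently fine $\cP$. Hence both families are Cauchy and have the same limit. The second moments are bounded, so the limit is a characteristic function. The convex order in Theorem~1, applied with a single pure piece, gives a lower bound on the increments of the limit. We have proved

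\medskip
{\bf Theorem 4}. Assume (\ref{hyp}) with $1<\ka<4/3$. Then the finite-dimensional distributions of $H_N$, jointly in space and time, converge to those of a process $\hh^G$ whose law depends only on $G$. They are the limits of those of $\hh^{G,\cP}$ as the mesh of $\cP$ tends to zero. For each $t$ the function $\hh^G(t,\cdot)-\hh^G(t,0)$ is a two-sided Brownian motion, and with an absolute constant $c>0$
\[\E\,|\hh^G(t,0)-\hh^G(s,0)|\ge c\,|G(t)-G(s)|^{1/3}.\]

\medskip
Every continuous $G$ with $G(0)=0$ and $\|G\|_\ka<\infty$ occurs. To see this take $T_N=N^\ka$, and let $N^{-1}\Gamma_N(T_N\,\cdot)$ be a piecewise linear interpolation of $G$ whose mesh tends to zero slowly enough.

\head{VII. Fixed fields}

Now let $\gamma$ be one field on $[0,\infty)$. If $\Gamma(t)/t\to\bar\gamma$, then (\ref{hyp}) holds with $T_N=N$ and $G(t)=\bar\gamma t$, because $\|\Gamma_N\|_\ka\le N$. Since $G$ is monotone, the kernels compose and $\hh^{G,\cP}$ does not depend on $\cP$.

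Next let $\gamma$ be random and independent of the clocks and the initial configuration. Suppose that for some $3/4<\alpha<1$
\be \E\,(\Gamma(t)-\Gamma(s))^2\le C|t-s|^{2\alpha},\qquad T^{-\alpha}\,\Gamma(T\,\cdot)\to G\ \ \mbox{in law in }C[0,1].\label{long}\ee
Choose $1/\alpha<\ka<4/3$. Every increment of $\Gamma$ in $[0,T]$ is a sum of increments over dyadic subintervals, at most two from each generation. So by Minkowski's inequality
\[\E\,\|\Gamma|_{[0,T]}\|_\ka\le C\sum_{i\ge0}2^{i/\ka}\,(2^{-i}T)^\alpha\le C\,T^\alpha.\]
Put $N=T^\alpha$, so that $T\le N^\ka$. The pair consisting of the rescaled path and its $\ka$-variation is tight. By Skorokhod's representation, every sequence of values of $T$ has a subsequence along which (\ref{hyp}) may be assumed to hold almost surely. Theorem 4 then gives

\medskip
{\bf Theorem 5}. (i) If $\Gamma(t)/t\to\bar\gamma\ne0$, then the finite-dimensional distributions of $N^{-1/3}H(Nt,\lfloor N^{2/3}x\rfloor)$ converge to those of the KPZ fixed point with kernels ${\cal K}_{\bar\gamma t}$ and Brownian initial data.

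(ii) Under (\ref{long}) the finite-dimensional distributions of
\[T^{-\alpha/3}\,H(Tt,\lfloor T^{2\alpha/3}x\rfloor),\qquad 0\le t\le1,\]
converge to those of the process that, given $G$, has the law of $\hh^G$.

\medskip
Part (i) covers every periodic field with nonzero mean, and almost every realization of every stationary ergodic one, however often it reverses. For an example of (ii) take $\gamma(t)={\rm sgn}\,\zeta_{\lfloor t\rfloor}$, where $\zeta_k$ is a centered stationary Gaussian sequence with covariance asymptotic to $ck^{2\alpha-2}$. The process is then a TASEP whose direction is reversed at random integer times, and $G$ is a multiple of fractional Brownian motion of index $\alpha$ \cite{Ta}. The limit is nondegenerate, by the lower bound in Theorem 4. Being a scaling limit it is self-similar, with growth exponent $\alpha/3$ and dynamical exponent $3/(2\alpha)$. As $\alpha$ decreases from $1$ to $3/4$, these pass from the KPZ values $1/3$ and $3/2$ to the Edwards--Wilkinson values $1/4$ and $2$.

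\end{document}
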